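\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\te}{\tilde\eta}
\newcommand{\tM}{\widetilde M}

\title[The least degree of an Azumaya algebra]{The least degree of an Azumaya algebra in a Brauer class can be almost the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $e\geq2$, we construct Brauer classes of index $e$ on smooth complex varieties of dimension $d$, affine or projective, all of whose Azumaya representatives have degree at least $d-O(\log d)$. This is asymptotically optimal. We also determine, for every $e$, the least dimension of a smooth projective complex variety over which an unramified division algebra of degree $e$ can fail to have an Azumaya maximal order. Quaternion examples exist on an abelian threefold and on a smooth affine complex fourfold.
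\end{abstract}

\maketitle

\section{Introduction}

Over a field, the degrees of the central simple algebras in a Brauer class are exactly the positive multiples of its index. Let $X$ be a smooth irreducible quasi-projective variety with function field $K$, and let $\alpha\in\Br(X)\subseteq\Br(K)$. The index of $\alpha$ over $K$ is still the greatest common divisor of the degrees of the Azumaya algebras in $\alpha$ \cite[Proposition 6.1]{AW3}. It is one of these degrees precisely when the division algebra of $\alpha$ has an Azumaya maximal order over $X$.

Two questions arise. How much larger than the index can the least degree be? In which dimension can a given degree first be missing?

By Auslander and Goldman \cite{AG}, no degree is missing in dimension at most $2$. Antieau and Williams \cite{AW1} found a class of index $2$ on a smooth affine complex sixfold that contains no Azumaya algebra of degree $2$, and left open dimensions $3$, $4$ and $5$. They later found, for each prime $p$, a class of index $p$ in dimension $2p+2$ containing no algebra of degree $p$ \cite{AW2}. Each of these theorems excludes one degree. A standard general position argument limits what can be excluded.

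\begin{proposition}\label{upper}
If $X$ is defined over an infinite field, every positive multiple $N\geq\dim X$ of the index of $\alpha$ is the degree of an Azumaya algebra in $\alpha$.
\end{proposition}

Our main theorem says that almost all the remaining degrees can be missing at once, whatever the index.

\begin{theorem}\label{main}
Let $e\geq2$ and let $p$ be a prime dividing $e$. For every sufficiently large $d$, there is a smooth complex variety of dimension $d$ with a Brauer class of period and index $e$ in which every Azumaya algebra has degree greater than
\[ d-2p^2(\log_pd+2). \]
The variety may be taken to be either affine or projective.
\end{theorem}

For a single degree we can remove the error term, still over $\CC$.

\begin{theorem}\label{exact}
Let $n=em$, where $e\geq2$, and $m\neq2$ is a positive integer prime to $e$. There are a smooth projective complex variety of dimension $n+1$ and a smooth affine complex variety of dimension $n+2$, each with a Brauer class of period and index $e$ that contains no Azumaya algebra of degree $n$.
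\end{theorem}

The dimension $n+1$ is optimal by Proposition \ref{upper}.

\begin{corollary}
Let $e\geq2$. There is a smooth projective complex $d$-fold with an unramified division algebra of degree $e$ having no Azumaya maximal order if and only if $d>e$. Smooth affine complex examples exist whenever $d\geq e+2$. In particular, the main theorem of \cite{AW1} holds in dimension $4$.
\end{corollary}
\begin{proof}
Take $m=1$ and multiply by a projective or affine space. On the affine fourfold obtained for $e=2$, all even degrees greater than $2$ occur by Proposition \ref{upper}.
\end{proof}

The next corollary measures the failure of Wedderburn's theorem.

\begin{corollary}
For large $d$, there is an Azumaya algebra on a smooth affine complex $d$-fold which has no idempotents but $0$ and $1$, and whose generic fiber is $\mathrm M_r(D)$, where $D$ is a quaternion division algebra and $r>d/2-4\log_2d-8$.
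\end{corollary}
\begin{proof}
Take an algebra $\mathcal A$ of least degree in the class given by Theorem \ref{main} for $e=2$. A nontrivial idempotent $\epsilon$ would give the smaller algebra $\epsilon\mathcal A\epsilon$ in the same class.
\end{proof}

The topology of a $d$-dimensional approximation to a classifying space, as used in \cite{AW1,AW2}, directly detects Chern classes only up to $c_{d/2}$. To reach $c_d$, we construct complete intersections with prescribed Chern numbers modulo a power of $p$. The construction is a residual intersection, as in Hironaka's smoothing of cycles \cite{Hi}. Adams's integrality theorem \cite{Ad} shows that the classes beyond the Lefschetz range do not affect these numbers. Prime degrees in Theorem \ref{exact} require different examples, built from abelian varieties.

We borrow several other ideas. Playing integrality against Hodge theory to obstruct Azumaya algebras goes back to Kresch \cite{Kr}, and was developed by Hotchkiss \cite{Ho} and de Jong and Perry \cite{dJP} to bound the index from below. Our use of Noether--Lefschetz loci follows Green and Voisin \cite{V2}; compare \cite{HP}. Removing a hypersurface whose cycles are all divisible follows Asok, Fasel and Hopkins \cite{AFH}.

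\section{Proof}

We write $K$ for topological $K$-theory and $K_0$ for algebraic $K$-theory. A variety is \emph{torsion-free} if its integral cohomology is. An even cohomology class is \emph{Hodge} if its component in each $H^{2k}$ is rational of type $(k,k)$.

\subsection{Twisted classes}

A $\mu_e$-gerbe on $X$ defines a class $\alpha\in\Br(X)$. There is an Azumaya algebra of degree $N$ in $\alpha$ if and only if there is a twisted vector bundle of rank $N$ on the gerbe. A \emph{twisted class} is an element of the Grothendieck group of twisted bundles. The ranks of twisted classes are the multiples of the index.

\begin{proof}[Proof of Proposition \ref{upper}]
Choose twisted bundles $P,P'$ whose ranks differ by $N$, with $P$ the larger. After twisting $P$ by an ample line bundle, $\mathcal Hom(P',P)$ is globally generated. The non-injective maps have codimension $N+1>\dim X$ in each fiber. So a general map $P'\to P$ has locally free cokernel of rank $N$.
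\end{proof}

Let $X$ be smooth and projective over $\CC$, and suppose the class of the gerbe is the reduction of $\beta\in H^2(X,\ZZ)$. The period of $\alpha$ is then the order of $\beta$ modulo $\NS(X)+eH^2(X,\ZZ)$. Topologically, the gerbe carries a twisted line bundle. Tensoring with its inverse turns a twisted class $\xi$ into a class $\xi^\tp\in K(X)$, and with the appropriate sign convention
\[ \ch(\xi^\tp)=\ch(\xi)\exp(\beta/e), \]
where $\ch(\xi)$ is Hodge; compare \cite{HS,Ho}. We call $\eta\in K(X)$ \emph{admissible} if $\ch(\eta)\exp(-\beta/e)$ is Hodge, and \emph{$k$-admissible} if this holds in $H^{\leq2k}$. If $\beta=xx'$ with $x,x'\in H^1(X,\ZZ)$, the symbol algebra gives a twisted bundle with Chern character $e$.

On a torus, $\ch$ identifies $K$ with the even integral cohomology, which has divided powers, and
\begin{equation}\label{torus}
c(\eta)=\exp\Big(\sum_{j\geq1}(-1)^{j-1}(j-1)!\ch_j(\eta)\Big).
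\end{equation}
Modulo $p$, the exponential depends only on its argument modulo $p$. In particular, $c_1,\dots,c_p$ determine $c$ modulo $p$.

The following lemma produces all our affine examples. In all but one application, $X_1=X$.

\begin{lemma}\label{affine}
Let $X_1\to X$ be a finite morphism of smooth projective complex varieties, with $X_1$ torsion-free. Fix a $\mu_e$-gerbe on $X$ whose class lifts to $H^2(X_1,\ZZ)$, and an integer $Q\geq1$. There is a nonempty affine open $U\subset X\times\mathbb A^1$ with the following property. If $\alpha|_U$ contains an Azumaya algebra of degree $N$, there is a twisted class $\xi$ of rank $N$ on $X$ such that $c_j(\xi^\tp)\equiv0\pmod Q$ on $X_1$ for all $j>N$.
\end{lemma}
\begin{proof}
Choose a generically finite surjection $\pi:X'\to X_1$, with $X'$ smooth and projective, such that $X'$ carries a twisted line bundle $\mathcal L$. Embed $X$ in $\PP^r$. Put $Q'=Q\deg\pi$, $k=\CC(t)$ and $\tau=t^{1/(r!Q')}$. Let $D\subset\PP^r\times\mathbb A^1$ be defined by the norm from $k(\tau)$ to $k$ of $x_0+\tau x_1+\dots+\tau^rx_r$, and let $U=(X\times\mathbb A^1)\setminus D$.

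Suppose $D$ has a point over a finitely generated extension $F/k$, and let $k'$ be the algebraic closure of $k$ in $F$. Some conjugate of $\tau$ has degree at most $r$ over $F$, and hence over $k'$. So $Q'$ divides $[k':k]$. In particular $U$ is nonempty. By Stein factorization, a subvariety of $X'\times\mathbb A^1$ lying over $D$ meets a general fiber $X'$ in a class divisible by $Q'$.

Extend a twisted bundle of rank $N$ on $U$ to a coherent twisted sheaf on $X\times\mathbb A^1$, and let $\xi$ be its class on a general fiber. Pull the class of the sheaf back to $X'\times\mathbb A^1$ and tensor with $\mathcal L^{-1}$. Its Chern classes $c_j$ with $j>N$ are cycles lying over $D$. So $Q'$ divides $c_j(\xi|_{X'}\otimes\mathcal L^{-1})$ for $j>N$. For a class of rank $N$, the ideal $(c_j:j>N)$ is unchanged by tensoring with a topological line bundle. Hence $Q'$ divides $\pi^*c_j(\xi^\tp)$. Now apply $\pi_*$.
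\end{proof}

\subsection{Complete intersections}

We often need to represent a class by a positive bundle. Let $\xi=[P]-[P']$ be a class, twisted or not, on a smooth projective $Z$ with ample line bundle $L$. Given $Q$, there are arbitrarily large $r$ with $[L^r]\equiv1$ in the finite ring $K(Z)/Q$. The bundle
\begin{equation}\label{positive}
(P\oplus P'^{\oplus(Q-1)})\otimes L^r
\end{equation}
then has the same topological class as $\xi$ modulo $Q$. Its rank may be made arbitrarily large. If $Q$ is sufficiently divisible, the two have the same Chern classes modulo any given $p^s$.

Write $\sigma_p(i)$ for the sum of the digits of $i$ in base $p$. The main technical result of the paper is the following.

\begin{proposition}\label{surgery}
Let $f:Z\to M$ be a finite morphism of smooth projective torsion-free varieties, where $Z$ has pure dimension $d\geq5$ and may be disconnected. Let $\beta\in H^2(M,\ZZ)$. Suppose that $c(T_Z)\equiv f^*c(\tau)\pmod{p^s}$ for some $\tau\in K_0(M)$. There are a smooth projective $\tM\supset M$ with a retraction onto $M$, and a smooth torsion-free $d$-fold $Y\subset\tM$, such that:
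\begin{enumerate}
\item $\int_Y\gamma\equiv-\int_Zf^*(\gamma|_M)\pmod{p^s}$ for all $\gamma\in H^{2d}(\tM,\ZZ)$;
\item every admissible $\eta\in K(Y)$ is of the form $\te|_Y+u$, where $\te\in K(\tM)$ is $\lfloor d/2\rfloor$-admissible and $\ch_j(u)=0$ for $j\leq d/2$;
\item for such $u$ and $j>d/2$, the $p$-adic valuation of $c_j(u)$ is at least
\[ \big(\lfloor d/2\rfloor-\sigma_p(j-1)\big)/(p-1); \]
\item $H^2(Y,\ZZ)/\NS(Y)=H^2(M,\ZZ)/\NS(M)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Use \eqref{positive} to choose a very positive bundle $F$ on $M$, of rank greater than $2d$, with $c(F)\equiv c(\tau-T_M)\pmod{p^s}$. A general section of $f^*F$ embeds $Z$ in the total space of $F$, away from the zero section $M$. The normal bundle has class $f^*(T_M+F)-T_Z$, so its total Chern class is $1$ modulo $p^s$.

Let $\tM$ be the blow-up along $Z$ of the projective completion of $F$. Write $i:E\to\tM$ for the exceptional divisor, $\zeta=-E|_E$, and $c$ for the codimension of $Z$. The projective bundle relation gives $\zeta^c\equiv0\pmod{p^s}$. Let $Y$ be the intersection of $c$ very general very ample divisors, each congruent to $-E$ modulo $p^s$, the last being sufficiently ample.

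We have $[Y]\equiv(-E)^c=-i_*\zeta^{c-1}$. This proves (1) for classes pulled back from the completion of $F$. For classes in the image of $i_*$, both sides of (1) vanish modulo $p^s$. These two kinds of class generate the cohomology.

By the Lefschetz theorem and duality, $Y$ is torsion-free, and $H^j(\tM,\ZZ)\to H^j(Y,\ZZ)$ is bijective for $j<d$ and injective with torsion-free cokernel for $j=d$. This gives (4). By the Noether--Lefschetz argument \cite[Chapter 3]{V1}, all Hodge classes in $H^d(Y,\QQ)$ come from $\tM$: the vanishing cohomology has irreducible monodromy and a nonzero $(d,0)$-part. So for admissible $\eta$, the classes $\ch_j(\eta)$ with $j\leq d/2$ come from $H^*(\tM,\QQ)$. On a torsion-free complex, the first nonzero component of a Chern character is integral, and every integral even class occurs in this way. We can therefore construct $\te$ one degree at a time. It is $\lfloor d/2\rfloor$-admissible because restriction is an injective map of Hodge structures in that range.

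Put $k=\lfloor d/2\rfloor+1$. Then $u$ is trivial on the $(2k-1)$-skeleton. For such a class, Adams's theorem \cite[Theorem 1]{Ad} says that $p^{\lfloor(j-k)/(p-1)\rfloor}\ch_j(u)$ is $p$-integral. As $2k>d$, we have $c_j(u)=\pm(j-1)!\ch_j(u)$. The valuation of $(j-1)!$ is $(j-1-\sigma_p(j-1))/(p-1)$, and (3) follows.
\end{proof}

We apply this to twisted Grassmannians. Let $B=B_1\times\dots\times B_l$, with $l\geq2$, be a very general product of principally polarized abelian surfaces. Its ring of Hodge classes is generated by the polarizations $\theta_i=x_iy_i+x_i'y_i'$. Put $\beta=\sum x_ix_i'$. A product of symbols gives a twisted bundle $\cW$ with $\ch(\cW)=e^l$. Let $T\subset B$ be the real $2l$-torus on which the $y_i,y_i'$ vanish. Hodge classes of positive degree vanish on $T$, whereas $\beta^j/j!$ is indivisible there for $j\leq l$.

Let $G\to B$ be the Grassmannian of rank $a$ quotients of $\cW^{\oplus k}$, where $a\equiv e\pmod{e^l}$. Let $\cQ$ be the universal twisted quotient, $q=\cQ^\tp$, and $\kappa_j=\ch_j(\cQ)$. We take $a$ and then $k$ so large that the map $G\to B\times BU$ given by $q-a$ is an equivalence in all degrees under consideration. In this range
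\[ H^*(G,\ZZ)=H^*(B,\ZZ)[c_1(q),c_2(q),\dots], \]
and the Hodge classes are the polynomials in the $\theta_i$ and $\kappa_j$.

Given a morphism $Z\to B$ and a twisted class $\xi$ of rank $e$ on $Z$, the bundle \eqref{positive} defines a finite morphism $f:Z\to G$, for suitable $a$ and $k$, with $f^*c(q)\equiv c(\xi^\tp)\pmod{p^s}$. We say that $f$ \emph{realizes} $\xi$. Untwisted classes are realized in the same way by maps to ordinary Grassmannians.

In every application below, $\alpha$ has period $e$ on $Y$ by (4). Subtracting a multiple of $\cW$ from $\cQ$ gives a twisted class of rank $e$, so the index is also $e$.

\subsection{All small degrees}

Let $R=(\ZZ/p^s)[t]/(t^p-1)$. For $F=\sum F_\mu t^\mu\in\ZZ[t]$, define integers $c_j(F)$ by
\[ \prod_\mu(1+\mu h)^{F_\mu}=\sum_jc_j(F)h^j. \]
These are the Chern classes of $F(\OO(1))$ on projective space.

\begin{lemma}\label{honest}
Suppose $F(1)=N>0$ and $c_j(F)\equiv0\pmod{p^s}$ for $N<j<N+ps$. Then the image of $F$ in $R$ is $\sum_{r=0}^{p-1}m_rt^r$ for integers $0\leq m_r\leq N$.
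\end{lemma}
\begin{proof}
Let $z_1,\dots,z_N\in\overline{\QQ}_p$ be the roots of $P(z)=\sum_{j\leq N}(-1)^jc_j(F)z^{N-j}$. Newton's identities give
\[ \sum_iz_i^j\equiv\sum_\mu F_\mu\mu^j\pmod{p^s}\qquad(0\leq j<N+ps). \]
The ring $\ZZ_p[z]/(P(z)(z^p-z)^s)$ is a product of local rings. Let $\epsilon$, of degree less than $N+ps$, represent the idempotent belonging to the maximal ideal $(p,z-r)$. Each $\epsilon(z_i)$ is $0$ or $1$. Evaluation at an integer $\mu$ maps the ring to $\ZZ/p^s$, so $\epsilon(\mu)\equiv1$ if $\mu\equiv r\pmod p$, and $\epsilon(\mu)\equiv0$ otherwise. Take $m_r=\sum_i\epsilon(z_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[ g=\lfloor\log_pd\rfloor+2,\quad o=(p-1)g,\quad s=pg-1,\quad s'=s+gp(s+o),\quad l=ps. \]
Then $2^od<p^s$. For $d$ large we have $4ps\leq d$, and the bound in Proposition \ref{surgery}(3) exceeds $s'=O(\log^2d)$.

For each $w\in\{0,p,2p,\dots,odp\}$ and each positive multiple $b\leq d$ of $p$, choose an abelian variety $A_{w,b}$ of dimension $d-b+1$. Let
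\[ Z=\coprod_{w,b}\PP^{b-1}\times A_{w,b},\qquad M=G\times G'\times\prod_{w,b}A_{w,b}, \]
where $G'$ is an ordinary Grassmannian with universal bundle $\tau$. Define $f:Z\to M$ on the component $(w,b)$ as follows. The map to $G$ lies over a point of $B$ and realizes $e+w(\OO(1)-1)$ modulo $p^{s'}$. The map to $G'$ realizes $T_Z$ modulo $p^{s'}$. The map to $A_{w,b}$ is the projection, and the maps to the other factors are constant. Let $Y$ be given by Proposition \ref{surgery} with modulus $p^{s'}$.

Suppose $\eta\in K(Y)$ comes from a twisted class of rank $N$, where $0<N\leq d-p(s+o)$, and that $c_j(\eta)\equiv0\pmod{p^{s'}}$ for all $j>N$. We derive a contradiction. Since $p(s+o)+1\leq2p^2g$, this proves the projective case, and Lemma \ref{affine}, applied in dimension $d-1$, proves the affine case.

On a fiber $\mathrm{Gr}\times G'$ of $M\to B\times\prod A_{w,b}$, the class $\te$ agrees on the $2d$-skeleton with an integral polynomial $\Gamma$ in the $\gamma$-operations of the two reduced universal bundles. For $w,b\in\ZZ$, let $F_{w,b}\in\ZZ[t]$ be the value of $\Gamma$ on the classes $w(t-1)$ and $b(t-1)$. Thus $F_{w,b}(1)=N$ and $F_{0,0}=N$. We study the images of these polynomials in $R$ in three steps.

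\emph{First, the sequences $F_{w,b}$, as either $w$ or $b$ runs through $p\ZZ$, have vanishing $o$-th differences in $R$.} Let $\Delta$ be the difference operator of step $1$ in either variable. Since $\gamma^i(w(t-1))=\binom wi(t-1)^i$, the polynomial $\Delta^jF_{w,b}$ is divisible by $(t-1)^j$. The difference operator of step $p$ is $D=(1+\Delta)^p-1\in\Delta^p+p\Delta\ZZ[\Delta]$. So at a primitive $p$-th root of unity $\omega$, the value of $D^oF_{w,b}$ is divisible by $(\omega-1)^{po}$, that is, by $p^{pg}$. Its value at $1$ is zero. Fourier inversion on $\ZZ/p$ loses one factor of $p$, so $D^oF_{w,b}=0$ in $R$.

\emph{Second, if $b=N+ps+pi$ with $0\leq i<o$, then $F_{w,b}\in R$ is independent of $w\in p\ZZ$.} Note that $p\mid N$ and $b\leq d$. Let $w\in\{0,p,\dots,odp\}$ and $N<j<b$. We have $c(\te)|_Y\equiv c(\eta)\pmod{p^{s'}}$ by Proposition \ref{surgery}(3). Apply part (1) to the product of $c_j(\te)c_1(\tau)^{b-1-j}$ with the point class of $A_{w,b}$. Only the component $(w,b)$ of $Z$ contributes, and we find
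\[ b^{\,b-1-j}c_j(F_{w,b})\equiv0\pmod{p^{s'}}. \]
The valuation of $b$ is less than $g$, and $b-1-j<p(s+o)$. So $p^s$ divides $c_j(F_{w,b})$.

By Lemma \ref{honest}, each coefficient of $F_{w,b}$ in $R$ is represented by an integer $m_r(w)\in[0,N]$. The $o$-th differences of this sequence are divisible by $p^s$ and bounded by $2^oN<p^s$, so they vanish. Thus $m_r$ is a polynomial of degree less than $o$ which takes at most $d$ values at $od+1$ points. It is therefore constant. The first step extends the conclusion to all $w\in p\ZZ$.

\emph{Third, $F_{a,b}=tF_{0,b}$ in $R$ for every $b$.} This is where the Brauer class enters. Let $\sum_\nu\Gamma_\nu(t)z^\nu$ be the value of $\Gamma$ on $a(z-1)$ and $b(t-1)$. Then $F_{0,b}=\sum\Gamma_\nu$ and $F_{a,b}=\sum\Gamma_\nu t^\nu$.

Map $T\times\PP^{ps}$ continuously to $M$, over the inclusion $T\subset B$, so that $q$ is trivial, $\tau$ has reduced class $b(t-1)$ with $t=\OO(1)$, and the abelian coordinates are constant. This space has real dimension $4ps\leq d$. By admissibility, $\ch(\te)\exp(-\beta/e)$ is given on it by the same polynomial in $\ch(\cQ)$ and $\ch(\tau)$ as on a fiber. Since $\ch(\cQ)=a\exp(-\beta/e)$ here, we obtain
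\[ \ch(\te)=\sum_\nu\ch(\Gamma_\nu(t))\exp\big((1-\nu)\beta/e\big). \]
The coefficient of $\beta^j/j!$ must come from $K(\PP^{ps})$. Hence $\sum_\nu(\nu-1)^j\Gamma_\nu$ lies in the ideal $(p^j,(t-1)^{ps})$ for $j\leq ps$. It therefore vanishes in $R$ for $s\leq j\leq ps$.

For $0<r<p$, choose $\epsilon\in\ZZ_p[z]$, of degree less than $ps$, which is $1$ modulo $(z-r)^s$ and $0$ modulo $(z-r')^s$ for the other $r'\in\{0,\dots,p-1\}$. It is divisible by $z^s$, so in $R$ we have
\[ \sum_{\nu\equiv1+r\bmod p}\Gamma_\nu=\sum_\nu\epsilon(\nu-1)\Gamma_\nu=0. \]
This completes the third step.

Since $p\mid a$, the last two steps show that $(t-1)F_{0,b}=0$ in $R$ for $o$ consecutive multiples $b$ of $p$. By the first step, this also holds for $b=0$. Thus $(t-1)N=0$ in $R$, which is impossible because $0<N<p^s$.
\end{proof}

\subsection{A single composite degree}

Call a $\mu_e$-gerbe on a smooth projective $(n+1)$-fold \emph{obstructed at $p$} if its Brauer class has period and index $e$, and $c_{n+1}(\xi^\tp)\not\equiv0\pmod p$ for every twisted class $\xi$ of rank $n$. As in Lemma \ref{affine}, we allow $\xi^\tp$ to be formed on a torsion-free finite cover.

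\begin{proposition}\label{composite}
Let $n=em$, and let $p$ divide $e$ but not $m$. If $n\geq3p$, there is a $\mu_e$-gerbe on an $(n+1)$-fold obstructed at $p$.
\end{proposition}
\begin{proof}
Let $C$ be an elliptic curve and $Z=C\times(C^p)^{n/p}$. Let $\delta_0,\dots,\delta_{n/p}$ be the pullbacks of the point classes of these factors, in $K_0$ or in cohomology. Map $Z$ to a point of $B$, and realize $\xi=e+\sum\delta_i$ modulo $p$ by $f:Z\to G$. By \eqref{torus},
\[ c(m\xi)\equiv(1+m\delta_0)\prod_{i>0}(1-m\delta_i)\pmod p. \]
Apply Proposition \ref{surgery} with $s=1$ and $\tau=0$. For $i\leq n$ we have $\sigma_p(i)<n/2$. Indeed, $\sigma_2(i)\leq\log_2(n+1)$, and $\sigma_p(i)\leq p+n/p-2$ for odd $p$. So $c(u)\equiv1$, and it suffices to prove that $f^*c(\te)\equiv c(m\xi)$ for every $p$-admissible $\te\in K(G)$ of rank $n$.

For $j\leq p$, write the component of $\ch(\te)\exp(-\beta/e)$ in $H^{2j}$ as a polynomial in the $\theta_i$ and $\kappa_i$. Let $\lambda_j$ be the coefficient of $\kappa_j$. For $j<p$, let $\nu_j$ be the coefficient of $\kappa_1\kappa_j$, doubled if $j=1$. Mapping $S^{2j}$ and $S^2\times S^{2j}$ to a fiber of $G$, by sums of Bott classes, shows that these are integers.

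Put $a'=a/e\equiv1\pmod e$. Let $T^2\subset T^4\subset T$ be the subtori lying in $B_1$ and $B_1\times B_2$. Map $T^2\times S^{2j}$ to $G$ with $q-a$ the Bott class, and map $T^4$ to $G$ with $q$ trivial. The integrals of $\ch(\te)$ over these spaces are the integers
\[ \frac{\lambda_j-\lambda_{j+1}}e-a'\nu_j\qquad\text{and}\qquad\frac{m-2a'\lambda_1+a'\lambda_2}e+a'^2\nu_1. \]
Hence $\lambda_j\equiv m\pmod e$ for all $j\leq p$.

On a fiber of $G$, the class $c_j(\te)$ is $\lambda_jc_j(q)$ plus an integral polynomial in lower Chern classes. Since $\delta_0^2=0$, it follows that $f^*c_j(\te)\equiv c_j(m\xi)$ for $j\leq p$. By \eqref{torus}, this holds for all $j$.
\end{proof}

When $n=4$, the class $c_4(u)$ can be odd, and the construction must be modified.

\begin{proposition}\label{four}
There is a $\mu_4$-gerbe on a fivefold obstructed at $2$.
\end{proposition}
\begin{proof}
Take $e=4$ and $l=2$, and replace $B_1$ by its blow-up at a point, with exceptional curve $\varepsilon$. Let $Z=B_1\times\PP^3$, mapping to $B_1\times\{0\}$. Let $V$ be the twisted bundle on $B_1$ with $\ch(V)=4$. The gerbe is trivial along $\varepsilon$, so
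\[ \xi=V+\OO_\varepsilon\boxtimes(\OO(1)-1) \]
is a twisted class. Realize it by $f:Z\to G$. As $\ch_1(\xi)=0$, we may arrange that $\det f^*\cQ$ is the square of a very ample line bundle of even class. Then the same is true of $f^*H$, for a very ample $H=\det\cQ\otimes L_B^4$ with $L_B$ very ample on $B$.

We first make $H$ a square. Let $U\to G\times\PP^r$, with $r$ large, be the $\CC^*$-bundle of isomorphisms $H\cong\OO(2)$. The map $f$ lifts to an embedding $Z\subset U$, along which the hyperplane class $h$ of $\PP^r$ is even. By the Gysin sequence, the cohomology of $U$ in our range is $H^*(B)[h,c_2(q),c_3(q),\dots]$, and $\kappa_1=2h-4c_1(L_B)$ is even.

The variety $U$ is the join of $G$ with the Veronese image of $\PP^r$, minus these two subvarieties, which have large codimension. By Bertini's theorem there is a smooth projective complete intersection $M\subset U$ of dimension $12$ containing $Z$. It is isotopic to a general one, so $M\to U$ is $12$-connected \cite[Part II, 1.2]{GM}. Thus $M$ is torsion-free. Apply Proposition \ref{surgery} to $Z\subset M$ with modulus $2$ and $\tau=T_{B_1}$, noting that $c(T_{\PP^3})\equiv1$. Let $\eta\in K(Y)$ be admissible of rank $4$.

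We claim that $c_1(\eta)\equiv\beta\pmod2$, and that $c_2(q)$ has odd coefficient in $c_2(\te)$. Both hold for the class $\eta_0$ of rank $4$ obtained from $q$ by subtracting a multiple of $\cW^\tp$. Put $\delta=\te-\eta_0$. By admissibility, $c_1(\delta)\in\NS(\tM)$ and
\[ c_2(\delta)+\beta c_1(\delta)/4=-\lambda\kappa_2+\gamma. \]
Here $\lambda\in\QQ$, and $\gamma$ is a rational combination of $i_*\NS(E)$ and of products of the divisor classes $\theta_1,\theta_2,\varepsilon,h,z$, where $z$ is the hyperplane class of the completion of $F$. We have
\[ -\kappa_2=c_2(q)-\tfrac12c_1(q)^2+\tfrac14\beta\kappa_1+\tfrac a{16}x_1x_1'x_2x_2', \]
where $\frac12c_1(q)^2$ is integral and $a/4$ is odd. The coefficients of $c_2(q)$ and $x_1x_1'x_2x_2'$ show that $\lambda\in4\ZZ$. So $\beta c_1(\delta)/4-\gamma$ is integral. The coefficients of $x_2x_2'\theta_1$, $x_1x_1'\theta_2$, $x_2x_2'\varepsilon$, $x_1x_1'h$, $x_1x_1'z$ and $i_*(x_1x_1')$ vanish in $\gamma$, so $4$ divides $c_1(\delta)$. This proves the claim.

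On $B$, we have $\int\beta^j\gamma=0$ for all $j>0$ and all Hodge $\gamma$. By push-forward the same holds on $Y$, so $\beta c_4(\eta)=0$. Wu's formulas give $c_5\equiv\mathrm{Sq}^2c_4+c_1c_4\equiv(K_Y+c_1)c_4$ for every class in $K(Y)$. By Proposition \ref{surgery}(3), $c_3(u)$ and $c_5(u)$ are even, and so $K_Yc_4(u)$ is even. Therefore, modulo $2$,
\[ \int_Yc_5(\eta)\equiv\int_YK_Yc_4(\te)\equiv\int_Y\mathrm{Sq}^2c_4(\te)\equiv\int_Z\mathrm{Sq}^2c_4(\te)\equiv\int_{\varepsilon\times\PP^3}c_4(\te), \]
where the last step uses $K_Z\equiv\varepsilon$.

Let $x,y$ be the hyperplane classes of $\varepsilon\times\PP^3$. Modulo $2$, all classes of positive degree on $M$ restrict to multiples of $x$, and $c_2(q)$ restricts to $xy$. By the claim, so does $c_2(\te)$. Write the restriction of $\te$ as $\eta'+\OO_{\mathrm{pt}}\boxtimes\sum a_j\OO(j)$, with $\eta'$ pulled back from $\PP^3$. Then $c(\eta')\equiv1$, so $c(\te)\equiv1+x\sum a_j/(1+jy)$. The coefficients of $xy$ and $xy^3$ agree modulo $2$, and hence the last integral is odd.
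\end{proof}

\subsection{A single prime degree}

\begin{proposition}\label{odd}
For every odd prime $p$, there is a $\mu_p$-gerbe on a $(p+1)$-fold obstructed at $p$.
\end{proposition}
\begin{proof}
Let $A_0$ be a very general abelian variety of dimension $(p+1)/2$ with polarization
\[ \omega=px_1x_3+x_2x_4+x_5x_6+\dots+x_px_{p+1}, \]
where the $x_i$ are a basis of $H^1(A_0,\ZZ)$; for $p=3$ only the first two terms occur. Let $y_i$ be the dual basis for the dual abelian variety. Let $A_1$ be the variety isogenous to the dual whose $H^1$ has basis $z_1=py_1$, $z_2=py_2$, $y_3,\dots,y_{p+1}$. Put $A=A_0\times A_1$. Let $X$ be its quotient by the free involution that translates $A_0$ by a point of order $2$ and acts by $-1$ on $A_1$. The invariant class $\beta=x_1x_2+z_1z_2$ defines a $\mu_p$-gerbe on $X$. Put
\[ \beta_\pm=\beta\pm(x_1z_1+x_2z_2)=(x_1\mp z_2)(x_2\pm z_1),\qquad\vartheta=\sum_{i\geq3}x_iy_i. \]
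Modulo $p$, the classes $\beta_+$ and $\beta$ differ by the Hodge class $p\sum x_iy_i$. So $\alpha$ is a symbol on $A$, and its index on $X$ divides $p$. It remains to prove the assertion about $c_{p+1}$, which also implies $\alpha\neq0$.

Let $\xi$ be a twisted class of rank $p$ on $X$, and let $v=\ch(\xi^\tp)\in H^*(A,\ZZ)$. It has even total degree in the $y_i$ and $z_i$. The class $v\exp(-\beta/p)$ is invariant under the Hodge group $\mathrm{Sp}(\omega)$, so
\begin{equation}\label{lie}
pLv=(L\beta)v\qquad\text{for }L\in\mathfrak{sp}(\omega).
\end{equation}
From now on we work modulo $p$, and grade by the degree in $x_1,x_2,z_1,z_2$. The element $L=(x_1\mapsto x_1,\ x_3\mapsto-x_3)$ gives $(x_1x_2-z_1z_2)v=0$. So $v$ has no terms of grade $0$ or $1$, and its part of grade $2$ is
\[ \beta u+\sum_{a,b=1}^2x_az_bu_{ab}, \]
where $u$ is even and the $u_{ab}$ are odd in the $y_i$. The constant term of $u$ is $1$, since $x_1x_2$ does not occur in a Hodge class.

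Write $\partial_i=\partial/\partial y_i$. The elements $(x_1\mapsto x_3)$, $(x_1\mapsto x_4,\ x_2\mapsto px_3)$ and $(x_2\mapsto x_4)$ lie in $\mathfrak{sp}(\omega)$. So do $(x_1\mapsto x_i,\ x_{i'}\mapsto\pm px_3)$ and $(x_2\mapsto x_i,\ x_{i'}\mapsto\pm x_4)$ for $i\geq5$ and suitable signs, where $x_{i'}$ is paired with $x_i$ in $\omega$. For these elements, \eqref{lie} reads
\[ (z_1\partial_i-x_2x_i)v=0\quad(i\geq3),\qquad(z_2\partial_i+x_1x_i)v=0\quad(i\geq4). \]
Comparing coefficients gives
\begin{align*}
\partial_iu+x_iu_{11}=\partial_iu_{22}+x_iu=x_iu_{12}=\partial_iu_{12}&=0&&(i\geq3),\\
\partial_iu+x_iu_{22}=\partial_iu_{11}+x_iu&=0&&(i\geq4).
\end{align*}
Thus $u_{12}$ is free of the $y_i$, and so is zero. The class $u_{11}-u_{22}$ is killed by $x_i$ and $\partial_i$ for $i\geq4$, so by parity it is a multiple of $y_3x_4\cdots x_{p+1}$. The torus in $\mathrm{Sp}(\omega)$ acting on $x_1,x_2,x_3,x_4$ with weights $1,-1,-1,1$ fixes $\beta$, and hence $v$. Our monomial has weight $2$, so $u_{11}=u_{22}$.

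Now $(\partial_i\pm x_i)(u\pm u_{11})=0$ for all $i\geq3$. Hence $u\pm u_{11}=P\exp(\pm\vartheta)$, where $P$ is the part of $u$ free of the $y_i$. The part of $v$ of grade $2$ is therefore
\[ \tfrac12P\big(\beta_+\exp(\vartheta)+\beta_-\exp(-\vartheta)\big)+x_2z_1u_{21}. \]
The top class of $A$ has grade $4$. In \eqref{torus}, the linear contribution to it is a multiple of $p!$, so only products of two terms of grade $2$ matter. The term $x_2z_1u_{21}$ annihilates all terms displayed. The nonconstant terms of $P$ contribute nothing, because the top class contains equally many $x_i$ and $y_i$ with $i\geq3$. So $c_{p+1}(\xi^\tp)$ is the top component of
\[ \frac{\beta_+\beta_-}{4(1+\vartheta)(1-\vartheta)}. \]
This is $x_1x_2z_1z_2\vartheta^{p-1}$, whose degree $\pm(p-1)!$ is prime to $p$.
\end{proof}

\begin{proposition}\label{two}
There is a $\mu_2$-gerbe on an abelian threefold obstructed at $2$.
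\end{proposition}
\begin{proof}
Let $(S,C)$ be a very general pair consisting of an abelian surface with polarization $\phi=xy+4zw$ and an elliptic curve with point class $st$. Here $x,y,z,w$ and $s,t$ are integral bases of $H^1$. Put $(x_1,y_1)=(x,y)$ and $(x_2,y_2)=(y,-x-y)$, so that $x_iy_i=xy$. Let $X_i$ be the threefold isogenous to $S\times C$ whose $H^1$ has basis
\[ x,\ y,\ z,\ w,\quad f_i=s-x_i/2,\quad g_i=t-y_i/2. \]
It maps to $S$ with fiber $C$. Put $\psi_i=f_iy_i+x_ig_i$. The Hodge classes in $H^2$ are spanned by $\phi$ and the polarization
\[ \theta_i=2st+\phi/2=2f_ig_i+\psi_i+xy+2zw \]
of type $(1,1,2)$. Those in $H^4$ are spanned by $xyzw$ and
\[ \phi st=xyf_ig_i+zw(4f_ig_i+2\psi_i+xy). \]
Let $\alpha_i\in\Br(X_i)$ be defined by $\beta_1=f_1y_2+x_2g_1$ and $\beta_2=f_2y_1+x_1g_2$. Our example is $(X_1,\beta_1)$.

Let $\eta\in K(X_1)$ be admissible of rank $2$. Then $c_1(\eta)\equiv\rho=\beta_1+i\psi_1+jxy\pmod2$ for some $i,j\in\{0,1\}$. In units of $xyf_1g_1$, we have $\beta_1^2=\psi_1^2=-2$ and $\beta_1\psi_1=1$, so $\rho^2=-2$. Put $k=4i-4j-2$. The class $\tau=\rho+kzw$ is orthogonal to $xyzw$ and $\phi st$. Tensoring $\eta$ with a topological line bundle changes neither $c_3$ nor the Hodge class $c_1^2-4\ch_2$. We may thus assume that $c_1=\tau$, and then $\tau\ch_2=\tau^3/4$. Since $\tau^3=-6k$,
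\[ c_3(\eta)=\tau^3/6-\tau\ch_2+2\ch_3\equiv-\tau^3/12=k/2\equiv1\pmod2. \]
In particular $\alpha_1\neq0$. It remains to split $\alpha_1$ by a quadratic extension.

On $X_1\times_SX_2$, write $s_i,t_i$ for the two copies of $s,t$. The Hodge class $2(s_1t_2+s_2t_1)+\phi/2$ is integral and congruent to $\beta_1+\beta_2$ modulo $2$. So $\alpha_1=\alpha_2$ there. A surface $\Sigma\subset X_2$ of class $\theta_2$ has degree $2$ over $S$. It therefore suffices to find a smooth such $\Sigma$ on which $\alpha_2$ vanishes, for then $X_1\times_S\Sigma\to X_1$ splits $\alpha_1$.

Replacing $z$ by $2z$ in the basis gives an \'etale double cover $X_2\to J$, where $J$ is principally polarized by $\theta_2$ and contains an elliptic curve of degree $2$. Such threefolds form an irreducible four-dimensional locus \cite{Bo}, which our family dominates. This locus contains the Jacobians of bielliptic plane quartics. So $J$ is the Jacobian of a smooth plane quartic, and its theta divisor $\Theta$ is smooth. Its preimage $\iota:\Sigma_0\to X_2$ moves in a pencil $\Sigma_\lambda$.

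Let $V=\ker\iota_*\subset H^2(\Sigma_0)$. The space $H^0(K_{\Sigma_0})$ is the sum of $H^0(K_\Theta)$ and a line spanned by an anti-invariant form $\sigma$, and $V^{2,0}=\CC\sigma$. The normal bundle of $\Sigma_0$ is $K_{\Sigma_0}$, and the pencil moves in the direction $\sigma$. By Griffiths's formula, the derivative of $V^{2,0}$ along the pencil is the image of $\sigma^2$ under the second map of the normal bundle sequence
\[ H^0(K_\Theta)\otimes H^0(K_{\Sigma_0})\to H^0(K_{\Sigma_0}^2)\to H^1(T_{\Sigma_0}\otimes K_{\Sigma_0}). \]
If it vanished, taking invariants would express $\sigma^2$ as a quadratic form in $H^0(K_\Theta)$. The Gauss map $\Theta\to\PP^2$ is finite and branched along the dual of the quartic, an irreducible curve of degree $12$. So the preimage of a reduced conic is reduced. The quadratic form would therefore be a square, making $\sigma$ invariant. Hence the derivative is nonzero.

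Choose a real class in $V^{1,1}$ that pairs nontrivially with the derivative. Its pairing with a generator of $V^{2,0}(\Sigma_\lambda)$ has a simple zero at $\lambda=0$, and a zero persists when the class is perturbed. So there is a nonempty open cone in $V_{\mathbb R}$ each of whose elements has type $(1,1)$ on some nearby $\Sigma_\lambda$.

Finally, $\iota_*\iota^*\beta_2=\theta_2\beta_2\equiv xyf_2g_2\equiv\phi st-xyzw\pmod2$, and $\iota_*$ is surjective on integral classes by the Lefschetz theorem. So there is $\nu\in H^2(\Sigma_0,\ZZ)$ with $\nu\equiv\iota^*\beta_2\pmod 2$ and $\iota_*\nu$ Hodge. By hard Lefschetz, the component of $\nu$ orthogonal to $V$ is the restriction of a Hodge class of $X_2$. Adding an element of $2V_\ZZ$, we may move its component in $V$ into the cone. Then $\nu$ is a divisor class on some smooth $\Sigma_\lambda$, and $\alpha_2$ vanishes there.
\end{proof}

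\begin{proof}[Proof of Theorem \ref{exact}]
Let $p$ be the least prime dividing $e$. The hypotheses on $m$ imply that $n\geq3p$, or $n=e=4$, or $n=e=p$. Propositions \ref{composite}--\ref{two} give in each case a gerbe on a smooth projective $(n+1)$-fold that is obstructed at $p$. It has no twisted bundle of rank $n$, because $c_{n+1}$ would vanish for such a bundle. Lemma \ref{affine}, with $Q=p$, gives the affine example. Period and index are unchanged by the purely transcendental extension of the function field.
\end{proof}

We do not know whether the logarithmic term in Theorem \ref{main} can be replaced by a constant, and we have not determined the exact projective threshold for the degrees excluded from Theorem \ref{exact}.

\end{document}
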